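\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\zoo}{\{0,1\}}
\newcommand{\moo}{\{-1,+1\}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Ccal}{\mathcal{C}}
\newcommand{\Hcal}{\mathcal{H}}
\newcommand{\Mcal}{\mathcal{M}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\degthr}{\deg_{\pm}}
\DeclareMathOperator{\sign}{sgn}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dc}{dc}
\DeclareMathOperator{\UPP}{UPP}
\DeclareMathOperator{\MAJ}{MAJ}
\DeclareMathOperator*{\Exp}{\mathbf{E}}
\DeclareMathOperator*{\Prob}{\mathbf{P}}
\newcommand{\srank}{\rk_{\pm}}
\newcommand{\Fro}{\mathrm{F}}

\begin{document}

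\title[The Sign-Rank of the Intersection of Two Halfspaces]
{Optimal Sign-Rank Bounds\\ for the Intersection of Two Halfspaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The \emph{dimension complexity} of a class of Boolean functions is the
least dimension of a real linear space that contains a
sign-representation of every member. We prove that intersections of two
halfspaces on $\zoo^n$ have dimension complexity $2^{\Theta(n)}$. This
extends Sherstov's $\Omega(n)$ bound on their threshold degree (2009)
from polynomials to arbitrary features. The best previous bound was
$2^{\Omega(\sqrt n)}$, due to Bun and Juvekar (2026). We also answer
their question on the largest possible gap in communication: an explicit
problem $F$ on $n$-bit inputs has unbounded-error complexity $O(\log n)$,
while $F\wedge F$ has complexity $\Theta(n)$. Both results come from a
new theorem that lifts the threshold degree of \emph{every} Boolean
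function to sign-rank. Its proof uses matrix scaling, hypercontractivity,
and a dimension count.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A standard way to learn a class $\Ccal$ of functions $\zoo^n\to\moo$ is
to make it linear. One looks for \emph{features}
$\phi_1,\dots,\phi_r\colon\zoo^n\to\RR$ such that each $f\in\Ccal$ can be
written as
\[
f(x)\equiv\sign\left(\sum_{i=1}^r\lambda_i\phi_i(x)\right),
\]
with real coefficients that depend on $f$. Linear programming then learns
$\Ccal$ under any distribution in time polynomial in $r$ and in the cost
of evaluating the features. The least possible $r$ is the
\emph{dimension complexity} $\dc(\Ccal)$. It equals the \emph{sign-rank}
of the matrix $[f(x)]_{f,x}$, that is, the least rank of a real matrix
with the same signs.

The classical features are the monomials of degree at most $d$. They
represent $f$ exactly when $d$ is at least the \emph{threshold degree}
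$\degthr(f)$. This choice yields, for example, the
$\exp\{\tilde O(n^{1/3})\}$-time algorithm of Klivans and
Servedio~\cite{KS} for polynomial-size DNF formulas. A lower bound on
threshold degree says nothing by itself about other features, and
excluding all of them is much harder. For DNF formulas, four decades
separate the degree bound of Minsky and Papert~\cite{MP} from the
corresponding dimension bound of Razborov and Sherstov~\cite{RS}.

This paper concerns the class $\Hcal_n$ of functions $f(x)\wedge g(x)$,
where $f$ and $g$ are halfspaces on $\zoo^n$. The threshold degree of
this class is understood. After lower bounds of $\omega(1)$~\cite{MP},
$\Omega(\log n/\log\log n)$~\cite{OS}, and
$\Omega(\sqrt n)$~\cite{She-high}, Sherstov~\cite{She-opt} proved the
optimal bound $\Omega(n)$, and he later made the construction
explicit~\cite{She-hardest}. On the algorithmic side, Alman, Patel, and
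Servedio~\cite{APS} recently learned intersections of two halfspaces in
time $2^{\tilde O(\sqrt n)}$ by a different method. It has remained
possible that a good set of features would do equally well on the
hypercube.

\subsection*{Our Results}

Table~\ref{tab:history} lists the known lower bounds on the number of
features needed for $\Hcal_n$. Bun, Mande, and Thaler~\cite{BMT} proved
the first superpolynomial bound for arbitrary features,
$n^{\Omega(\log n)}$, using intersections of two majorities. Bun and
Juvekar~\cite{BJ} proved a bound of $2^{\Omega(d)}$ for intersections of
two halfspaces on a $d$-dimensional integer grid with $\Theta(d)$ bits
per coordinate. On the hypercube, this gives
$\dc(\Hcal_n)\geq2^{\Omega(\sqrt n)}$, and they showed that their
construction can give no more. We determine the exponent up to a constant
factor.

\begin{table}[b]
\begin{center}
\begin{tabular}{l@{\hspace{9mm}}l@{\hspace{9mm}}l}
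\textit{Lower bound} & \textit{Features} & \textit{Reference}\\
\hline
\rule{0pt}{12pt}$2^{\Omega(n)}$ & all monomials up to some degree
   & \cite{She-opt,She-hardest}\\
$n^{\Omega(\log n)}$ & arbitrary & \cite{BMT}\\
$2^{\Omega(\sqrt n)}$ & arbitrary & \cite{BJ}\\
$2^{\Omega(n)}$ & arbitrary & this paper
\end{tabular}
\end{center}
\caption{Number of features needed for intersections of two halfspaces
on $\zoo^n$.}
\label{tab:history}
\end{table}

\begin{theorem}[Main result]
\label{thm:main}
The class of intersections of two halfspaces on $\zoo^n$ satisfies
\[
\dc(\Hcal_n)=2^{\Theta(n)}.
\]
\end{theorem}

There are only $2^{o(n)}$ monomials of degree $o(n)$, so the main theorem
of~\cite{She-opt} is the special case of Theorem~\ref{thm:main} in which
the features are low-degree monomials. Our proof uses that special case
as an ingredient.

Sign-rank also governs communication. Let $\UPP(F)$ be the least cost of
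a private-coin protocol that computes $F(x,y)$ with probability greater
than $1/2$ on every input. Write $F\wedge F$ for the conjunction of two
independent instances of $F$. Bun and Juvekar~\cite{BJ} found a problem
on $n$-bit inputs with $\UPP(F)=O(\log n)$ and
$\UPP(F\wedge F)=\Omega(\sqrt n)$. They asked whether $\sqrt n$ can be
replaced by $n$, as had been suspected in~\cite{BMT}. We show that it
can.

\begin{theorem}
\label{thm:upp}
There are coefficients $a_0,a_1,\dots,a_n$, computable in time polynomial
in $n$, such that the function $F_n\colon\zoo^n\times\zoo^n\to\moo$ given
by $F_n(x,y)=\sign(a_0+\sum_{i=1}^n a_ix_iy_i)$ satisfies
\[
\UPP(F_n)\leq\log n+O(1),\qquad \UPP(F_n\wedge F_n)=\Theta(n).
\]
\end{theorem}

Both theorems follow from a statement that has nothing to do with
halfspaces. For $f\colon\zoo^m\to\moo$ and an integer $k\geq2$, consider
the matrix
\begin{equation}
A_{f,k}=\Bigl[f(y_{1,z_1},y_{2,z_2},\dots,y_{m,z_m})\Bigr]_
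{z\in\{1,\dots,k\}^m,\;y\in\zoo^{m\times k}}.
\label{eqn:A-def}
\end{equation}
This is the composition of $f$ with the index gadget~\cite{RM}. Up to
transposition, it is a submatrix of a pattern matrix~\cite{She-pattern}.

\begin{theorem}[Lifting theorem]
\label{thm:lifting}
Let $f\colon\zoo^m\to\moo$ have threshold degree $d\geq1$. Then for every
$k\geq2$, the sign-rank of $A_{f,k}$ satisfies
\[
\left(\frac{d^2}{30\,m^2}\cdot\frac{k}{\log k}\right)^{d}
\;\leq\;\srank(A_{f,k})\;\leq\;
\left(\frac{\e m}{d}\cdot k\right)^{d}.
\]
\end{theorem}

Thus $\srank(A_{f,k})=k^{d+o(1)}$ as $k\to\infty$, and
$\UPP(A_{f,k})=\Theta(d\log k)$ already for $k$ polynomial in $m/d$. The
existence of a lifting theorem for sign-rank that applies to every $f$ is
recorded as open in~\cite{BMT,BJ}. The strongest form of that problem
asks for a gadget of constant size. We achieve constant size when
$d=\Omega(m)$, which is the case needed for halfspaces, and polynomial
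size in general.

Section~\ref{sec:main} contains further consequences. We show that any
small set of features fails on almost all functions in our hard family.
We determine the logarithm of the dimension complexity, up to a constant
factor, for every bound on the weights of the two halfspaces. We also
treat threshold-of-majority circuits and the intersection of a halfspace
with a majority.

\subsection*{Our Techniques}

A bound $\degthr(f)\geq d$ is certified by a nonzero function $\psi$ that
satisfies $f\psi\geq0$ and is orthogonal to all polynomials of degree
less than $d$. Earlier passages from degree to
sign-rank~\cite{She-symm,RS,SW,BMT} rest on Forster's
method~\cite{Forster}, which normalizes a low-rank matrix so that its
entries are large on average. The certificate must then be
\emph{smooth}, meaning that it is not too small on almost all inputs.
Otherwise the large entries may sit where $\psi$ does not see them. The
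argument of~\cite{BJ} carries out a similar program on the sphere.

We accept an arbitrary certificate and never estimate the entries of the
representing matrix. Abbreviate $y|_z=(y_{1,z_1},\dots,y_{m,z_m})$, and
let $\xi_z(y)=\pm1$ be the parity of these $m$ bits. Given a matrix $P$
with the same signs as $A_{f,k}$, we study
\[
Q=\bigl[P_{z,y}\,\psi(y|_z)\,\xi_z(y)\bigr]_{z,y}.
\]
The proof has three steps.

First, the numbers $P_{z,y}\psi(y|_z)$ are nonnegative. After scaling rows
and columns, which cannot increase the rank, each row becomes a
probability distribution that is fairly well spread out
(Section~\ref{sec:scaling}). Second, such a distribution correlates with
few parities. Consequently, if each coordinate of $z$ is confined to a
random set of $\ell\ll k$ values, the remaining $\ell^m$ rows of $Q$ have
close to full rank (Section~\ref{sec:grids}). Third, $\psi$ times parity
is a polynomial of degree at most $m-d$. On the same rows, this bounds
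the rank of $Q$ by roughly $\binom md\ell^{m-d}\rk P$. Comparing the two
estimates bounds $\rk P$ from below (Section~\ref{sec:lifting}).

The individual tools are known. Multiplying a certificate by parity goes
back to Aspnes et al.~\cite{ABFR}, and the dimension count is in the
spirit of Smolensky~\cite{Smolensky}. Barak et al.~\cite{BDWY} combined
matrix scaling with the trace bound on rank in their study of design
matrices. We use hypercontractivity as Kahn, Kalai, and
Linial~\cite{KKL} did. Bounds similar in shape to
Theorem~\ref{thm:lifting} occur in the lifting of Nullstellensatz
degree~\cite{PR,dRMNPRV}. Our contribution is to combine these tools so
that smoothness is not needed.

\section{Preliminaries}
\label{sec:prelim}

\subsection*{Notation.}
Boolean functions take values in $\moo$, with $-1$ meaning ``true.'' We
write $[k]=\{1,\dots,k\}$, and $\log$ is the logarithm to base $2$. For
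$z,z'\in[k]^m$, the number of coordinates in which they differ is
$\Delta(z,z')$. We regard $y\in\zoo^{m\times k}$ as $m$ \emph{blocks} of
$k$ bits each and put
\[
y|_z=(y_{1,z_1},\dots,y_{m,z_m}),\qquad
\xi_z(y)=(-1)^{y_{1,z_1}+\cdots+y_{m,z_m}}.
\]
A tuple of permutations $\tau=(\tau_1,\dots,\tau_m)\in(S_k)^m$ acts by
$(\tau z)_i=\tau_i(z_i)$ and $(\tau y)_{i,\tau_i(j)}=y_{i,j}$. Clearly,
\begin{equation}
(\tau y)|_{\tau z}=y|_z.
\label{eqn:symmetry}
\end{equation}

A \emph{halfspace} is a function $h\colon\zoo^n\to\moo$ of the form
$h(x)=\sign(w_0+\sum w_ix_i)$. Its \emph{weight} is the least value of
$|w_0|+\cdots+|w_n|$ over representations with integer coefficients. The
halfspace $\MAJ_n$ is true when more than half of its $n$ input bits
are~$1$. For Boolean functions $f$ on $X$ and $g$ on $X'$, the function
$f\wedge g$ on $X\times X'$ maps $(x,x')$ to $f(x)\wedge g(x')$.

\subsection*{Fourier transform.}
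For $S\subseteq[n]$, let $\chi_S(x)=(-1)^{\sum_{i\in S}x_i}$. Every
$\phi\colon\zoo^n\to\RR$ expands as $\phi=\sum_S\hat\phi(S)\chi_S$, where
$\hat\phi(S)=\Exp_x[\phi(x)\chi_S(x)]$ and $x$ is uniform. We need the
hypercontractive inequality~\cite{Bonami,Beckner}.

\begin{theorem}[Bonami; Beckner]
\label{thm:bonami}
For every $\phi\colon\zoo^n\to\RR$ and $0<p\leq1$,
\[
\sum_{S\subseteq[n]}p^{|S|}\hat\phi(S)^2
\leq\left(\Exp_x|\phi(x)|^{1+p}\right)^{2/(1+p)}.
\]
\end{theorem}

Call a probability distribution on a finite set $X$ \emph{$K$-flat} if no
point has probability greater than $K/|X|$. Necessarily $K\geq1$.

\begin{corollary}
\label{cor:flat}
If $\pi$ is a $K$-flat distribution on $\zoo^n$ and $0<p\leq1$, then
\[
\sum_{S\subseteq[n]}p^{|S|}\Bigl(\Exp_{x\sim\pi}\chi_S(x)\Bigr)^2
\leq K^{2p}.
\]
\end{corollary}

\begin{proof}
The function $\phi=2^n\pi$ has $\hat\phi(S)=\Exp_{x\sim\pi}\chi_S(x)$ and
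$\Exp\phi^{1+p}\leq K^p\Exp\phi=K^p$. Theorem~\ref{thm:bonami} bounds the
sum by $K^{2p/(1+p)}\leq K^{2p}$.
\end{proof}

\subsection*{Matrices.}
A real matrix $P$ \emph{sign-represents} a $\pm1$ matrix $A$ if
$A_{ij}P_{ij}>0$ for all $i,j$. The \emph{sign-rank} $\srank(A)$ is the
least rank of such a $P$. It does not increase on passing to a submatrix.
We identify a two-party function $F$ with the matrix $[F(x,y)]_{x,y}$.
Paturi and Simon~\cite{PS} proved that
\begin{equation}
\UPP(F)=\log\srank(F)\pm O(1).
\label{eqn:paturi-simon}
\end{equation}
The entrywise product of two matrices of rank $1$ has rank at most $1$.
Hence, for matrices $P$ and $R$ of the same size,
\begin{equation}
\rk\,[P_{ij}R_{ij}]_{i,j}\leq\rk P\cdot\rk R.
\label{eqn:hadamard}
\end{equation}
Let $\|M\|_\Fro=(\sum M_{ij}^2)^{1/2}$. The next bound is standard; see
Alon~\cite{Alon}. We give the proof because our matrices are not
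symmetric.

\begin{proposition}
\label{prop:trace}
Every nonzero real square matrix $M$ has
$\rk M\geq(\tr M)^2/\|M\|_\Fro^2$.
\end{proposition}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto the column space of $M$. By
the Cauchy--Schwarz inequality,
$|\tr M|=|\tr(\Pi M)|\leq\|\Pi\|_\Fro\|M\|_\Fro
=\sqrt{\rk M}\,\|M\|_\Fro$.
\end{proof}

\subsection*{Threshold degree.}
The threshold degree $\degthr(f)$ of $f\colon\zoo^m\to\moo$ is the least
degree of a real polynomial $q$ with $f(u)q(u)>0$ for all $u$. Gordan's
theorem of the alternative gives the following well-known certificate;
see~\cite{ABFR,OS}.

\begin{proposition}
\label{prop:dual}
If $\degthr(f)=d\geq1$, then there is a function
$\psi\colon\zoo^m\to\RR$, not identically zero, such that
$f(u)\psi(u)\geq0$ for all $u$ and $\hat\psi(S)=0$ for all $|S|<d$.
\end{proposition}

We call $\psi$ a \emph{dual witness} for $f$. The only fact about
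halfspaces that Theorems~\ref{thm:main} and~\ref{thm:upp} require is the
following.

\begin{theorem}[Sherstov]
\label{thm:sherstov}
There are absolute constants $\gamma>0$ and $m_0\geq1$ such that for
every $m\geq m_0$, some halfspace $h_m\colon\zoo^m\to\moo$ has
\[
\degthr(h_m\wedge h_m)\geq\gamma m.
\]
One may require in addition either that $h_m$ have weight at most $2^m$,
or that integer coefficients for $h_m$ be computable in time polynomial
in $m$.
\end{theorem}

The first version is the main result of~\cite[\S6]{She-opt}. The
halfspace there has $2\lfloor m/2\rfloor$ variables and weight
$O(m2^{\alpha m/2})$ for a small constant $\alpha$, and for odd $m$ we add
a dummy variable. The second version
is~\cite[Thms.~1.1 and~1.4]{She-hardest}.

\section{Flat Distributions by Matrix Scaling}
\label{sec:scaling}

Suppose that $P$ sign-represents $A_{f,k}$ and that $\psi$ is a dual
witness for $f$. The numbers $P_{z,y}\psi(y|_z)$ are nonnegative, but we
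know nothing about their magnitudes. In this section we rescale them so
that every row is a flat distribution, with a flatness parameter that
depends on neither $P$ nor $\psi$. We begin with a variant of the
Sinkhorn--Knopp theorem~\cite{SK} and its usual proof by entropy
maximization.

\begin{lemma}
\label{lem:scaling}
Let $G=[G_{z,y}]_{z\in Z,\,y\in Y}$ be a nonzero matrix with nonnegative
entries. Suppose that all rows have the same number of nonzero entries,
and likewise all columns. Then there are positive reals $a_z,b_y$ such
that the matrix $[a_zb_yG_{z,y}]$ has all row sums $1/|Z|$ and all column
sums $1/|Y|$.
\end{lemma}

\begin{proof}
Let $E=\{(z,y):G_{z,y}>0\}$. Consider the probability distributions
$\sigma$ on $E$ whose marginals on $Z$ and $Y$ are uniform. They form a
compact convex set, which by hypothesis contains the uniform distribution
$\sigma_0$ on $E$. Choose $\sigma$ in this set to maximize the continuous
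function
\[
\Phi(\sigma)=\sum_{(z,y)\in E}\sigma(z,y)\ln\frac{G_{z,y}}{\sigma(z,y)},
\]
where a term with $\sigma(z,y)=0$ is read as $0$.

We claim that $\sigma$ is positive on $E$. Replace $\sigma$ by
$(1-t)\sigma+t\sigma_0$ and let $t\searrow0$. A term with $\sigma(z,y)>0$
changes by $O(t)$, whereas a term with $\sigma(z,y)=0$ increases by
$|E|^{-1}t\ln(1/t)+O(t)$. A term of the second kind would therefore
contradict maximality.

It follows that $\sigma$ is a local maximum of the smooth function $\Phi$
on the affine subspace defined by the marginal constraints. So there are
Lagrange multipliers $\lambda_z,\mu_y$ with
\[
\ln\frac{G_{z,y}}{\sigma(z,y)}-1=\lambda_z+\mu_y,\qquad(z,y)\in E.
\]
Put $a_z=\e^{-1-\lambda_z}$ and $b_y=\e^{-\mu_y}$. Then $a_zb_yG_{z,y}$
equals $\sigma(z,y)$ on $E$ and vanishes elsewhere.
\end{proof}

To meet the regularity hypothesis, we keep only the columns whose blocks
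are balanced.

\begin{theorem}
\label{thm:flat}
Let $f\colon\zoo^m\to\moo$ have a dual witness $\psi$, let $k\geq2$, and
let $P$ sign-represent $A_{f,k}$. Then there are reals
$\alpha_z,\beta_y\geq0$ such that for every $z\in[k]^m$, the function
\[
\pi_z(y)=\alpha_z\,\beta_y\,P_{z,y}\,\psi(y|_z)
\]
is a $k^{2m}$-flat probability distribution on $\zoo^{m\times k}$.
\end{theorem}

\begin{proof}
Let $Z=[k]^m$, and let $Y$ consist of those $y\in\zoo^{m\times k}$ with
exactly $\lfloor k/2\rfloor$ ones in each block. The identity
$2^k=2+\sum_{j=1}^{k-1}\binom kj$ writes $2^k$ as a sum of $k$ terms, each
at most $\binom k{\lfloor k/2\rfloor}$. Thus
\begin{equation}
|Y|\geq(2^k/k)^m.
\label{eqn:Y-size}
\end{equation}

Define $G_{z,y}=P_{z,y}\psi(y|_z)$ for $z\in Z$ and $y\in Y$. Since
$P_{z,y}$ is nonzero with sign $f(y|_z)$, we have $G_{z,y}\geq0$, with
equality exactly when $\psi(y|_z)=0$. Every block of a string $y\in Y$
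contains both a $0$ and a $1$. Hence $y|_z$ takes all values in $\zoo^m$
as $z$ varies, and $G\neq0$. The group $(S_k)^m$ acts transitively on $Z$
and on $Y$, and by~\eqref{eqn:symmetry} it preserves the support of $G$.
Therefore $G$ satisfies the hypothesis of Lemma~\ref{lem:scaling}.

Take $a_z,b_y$ from that lemma. Put $\alpha_z=k^ma_z$, and put
$\beta_y=b_y$ for $y\in Y$ and $\beta_y=0$ otherwise. The row sums show
that each $\pi_z$ is a probability distribution. No entry exceeds the sum
of its column, so that
\[
\pi_z(y)\leq\frac{k^m}{|Y|}\leq\frac{k^{2m}}{2^{mk}}
\]
by~\eqref{eqn:Y-size}.
\end{proof}

\section{Analysis of Random Grids}
\label{sec:grids}

An \emph{$\ell$-grid} is a set $B=B_1\times\cdots\times B_m\subseteq[k]^m$
with $|B_1|=\cdots=|B_m|=\ell$. Our goal in this section is to show that
for any family of flat distributions $\pi_z$, the functions $\pi_z\xi_z$
span a space of large dimension as $z$ ranges over a suitable grid. We
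will test these functions against the parities $\xi_{z'}$. The test with
$z'=z$ gives exactly $1$, and the following lemma controls the others.

\begin{lemma}
\label{lem:row}
Let $\pi$ be a $K$-flat distribution on $\zoo^{m\times k}$, where
$k\geq2$. Then for every $z\in[k]^m$ and $0<p\leq1$,
\[
\sum_{z'\in[k]^m}p^{\Delta(z,z')}
\Bigl(\Exp_{y\sim\pi}[\xi_z(y)\xi_{z'}(y)]\Bigr)^2\leq K^{2p}.
\]
\end{lemma}

\begin{proof}
Let $I=\{(i,j)\in[m]\times[k]:j\neq z_i\}$, and define
$T\colon\zoo^{m\times k}\to\zoo^I$ by
\[
(Ty)_{i,j}=y_{i,j}\oplus y_{i,z_i}.
\]
Every point of $\zoo^I$ has exactly $2^m$ preimages. For $y\sim\pi$, the
string $Ty$ therefore takes each value with probability at most
$2^m\cdot K2^{-mk}=K2^{-|I|}$. In other words, its distribution is
$K$-flat.

For $z'\in[k]^m$, let $S(z')=\{(i,z'_i):z'_i\neq z_i\}\subseteq I$. The
map $z'\mapsto S(z')$ is injective, $|S(z')|=\Delta(z,z')$, and
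\[
\xi_z(y)\xi_{z'}(y)=\chi_{S(z')}(Ty).
\]
The sum in the lemma is thus a subsum of the one in
Corollary~\ref{cor:flat}, applied to the distribution of $Ty$.
\end{proof}

The weights $p^{\Delta(z,z')}$ are exactly what a random grid supplies.

\begin{theorem}
\label{thm:grid}
Let $k\geq2$. For each $z\in[k]^m$, let $\pi_z$ be a $K$-flat
distribution on $\zoo^{m\times k}$. Then for every $\ell\in[k]$, there is
an $\ell$-grid $B$ such that
\[
\rk\,\bigl[\pi_z(y)\xi_z(y)\bigr]_{z\in B,\;y\in\zoo^{m\times k}}
\geq\ell^m\,K^{-2\ell/k}.
\]
\end{theorem}

\begin{proof}
Put $p=\ell/k$, and for $z,z'\in[k]^m$ define
\begin{equation}
M_{z,z'}=\sum_y\pi_z(y)\xi_z(y)\cdot\xi_{z'}(y).
\label{eqn:M-def}
\end{equation}
For a grid $B$, let $M_B=[M_{z,z'}]_{z,z'\in B}$. Choose $B_1,\dots,B_m$
independently and uniformly among the $\ell$-element subsets of $[k]$.
For fixed $z$ and $z'$,
\[
\Prob[z\in B\text{ and }z'\in B]
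=\left(\frac\ell k\right)^{m}
 \left(\frac{\ell-1}{k-1}\right)^{\Delta(z,z')}
\leq p^{m+\Delta(z,z')},
\]
with the convention $0^0=1$. Applying Lemma~\ref{lem:row} to each $\pi_z$,
we obtain
\[
\Exp\|M_B\|_\Fro^2
\leq p^m\sum_{z}\sum_{z'}p^{\Delta(z,z')}M_{z,z'}^2
\leq p^mk^mK^{2p}=\ell^mK^{2p}.
\]
Fix a grid $B$ with $\|M_B\|_\Fro^2\leq\ell^mK^{2p}$. Since $M_{z,z}=1$
for all $z$, the trace of $M_B$ is $\ell^m$.
Proposition~\ref{prop:trace} now gives $\rk M_B\geq\ell^mK^{-2p}$.
Finally, \eqref{eqn:M-def} expresses $M_B$ as a product of two matrices,
the first of which is the matrix in the theorem. The rank of that matrix
is therefore at least $\rk M_B$.
\end{proof}

\section{From Threshold Degree to Sign-Rank}
\label{sec:lifting}

So far we have used only the signs of the dual witness. We now use its
orthogonality to low-degree polynomials, which forces a large drop in
rank on \emph{every} grid. Theorem~\ref{thm:lifting} will follow because
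the sign-representing matrix has to make up for this drop.

\begin{lemma}
\label{lem:low-rank}
Let $1\leq d\leq m$, and let $\psi\colon\zoo^m\to\RR$ satisfy
$\hat\psi(S)=0$ for $|S|<d$. Let $B\subseteq[k]^m$ be an $\ell$-grid with
$\ell\geq m/d$. Then
\[
\rk\,\bigl[\psi(y|_z)\xi_z(y)\bigr]_{z\in B,\;y\in\zoo^{m\times k}}
\leq\ell^m\left(\frac{\e m}{\ell d}\right)^d.
\]
\end{lemma}

\begin{proof}
Since $\xi_z(y)=\chi_{[m]}(y|_z)$, we have
\[
\psi(y|_z)\xi_z(y)=\sum_{|S|\geq d}\hat\psi(S)\,\chi_{[m]\setminus S}(y|_z).
\]
The term for $S$ depends on $z$ only through the coordinates outside $S$.
As a matrix with rows indexed by $B$, it has at most $\ell^{m-|S|}$
distinct rows. The rank in question is therefore at most
$\ell^m\sum_{j\geq d}\binom mj\ell^{-j}$. With $t=\ell d/m\geq1$,
\[
\sum_{j=d}^m\binom mj\ell^{-j}
\leq t^{-d}\sum_{j=0}^m\binom mj\left(\frac t\ell\right)^j
=t^{-d}\left(1+\frac dm\right)^m
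\leq\left(\frac\e t\right)^d.\qedhere
\]
\end{proof}

\begin{theorem}
\label{thm:lifting-ell}
Let $f\colon\zoo^m\to\moo$ have threshold degree $d\geq1$. Then for all
integers $k\geq2$ and $\ell$ with $m/d\leq\ell\leq k$,
\[
\srank(A_{f,k})\geq\left(\frac{\ell d}{\e m}\right)^d k^{-4m\ell/k}.
\]
\end{theorem}

\begin{proof}
Let $P$ sign-represent $A_{f,k}$, and let $\psi$ be a dual witness for
$f$. Theorem~\ref{thm:flat} provides $k^{2m}$-flat distributions $\pi_z$
with
\begin{equation}
\pi_z(y)\xi_z(y)=\alpha_z\beta_y\cdot P_{z,y}\cdot\psi(y|_z)\xi_z(y).
\label{eqn:factorization}
\end{equation}
Let $B$ be the $\ell$-grid given by Theorem~\ref{thm:grid} for these
distributions, and view both sides of~\eqref{eqn:factorization} as
matrices with rows $z\in B$. The left side has rank at least
$\ell^mk^{-4m\ell/k}$. By~\eqref{eqn:hadamard} and
Lemma~\ref{lem:low-rank}, the right side has rank at most
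$\rk P\cdot\ell^m(\e m/(\ell d))^d$. Comparing the two bounds gives the
claimed lower bound on $\rk P$.
\end{proof}

Only the choice of $\ell$ is left.

\begin{proof}[Proof of Theorem~\textup{\ref{thm:lifting}}]
Put $s=kd/(m\log k)$, so that $s\leq k$. The lower bound to be proved is
$(sd/(30m))^d$. It is trivial unless $s>30m/d\geq30$, which we assume.
Then $\ell=\lfloor s/4\rfloor$ satisfies $m/d\leq s/5\leq\ell\leq k$, and
\[
k^{-4m\ell/k}\geq k^{-ms/k}=2^{-d}.
\]
Theorem~\ref{thm:lifting-ell} gives
$\srank(A_{f,k})\geq(sd/(10\,\e m))^d$, which suffices since $10\,\e<30$.

For the upper bound, let $q$ be a polynomial of degree $d$ that
sign-represents $f$. Each row of $[q(y|_z)]_{z,y}$ is a linear combination
of monomials in $y$ that have degree at most $d$ and use at most one
variable from each block. The number of such monomials is
$\sum_{j\leq d}\binom mjk^j\leq(\e mk/d)^d$.
\end{proof}

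\begin{corollary}
\label{cor:upp-lifting}
There is an absolute constant $C$ with the following property. If
$f\colon\zoo^m\to\moo$ has threshold degree $d\geq1$ and $k\geq C(m/d)^3$,
then $\UPP(A_{f,k})=\Theta(d\log k)$.
\end{corollary}

\begin{proof}
We have $m/d\leq k^{1/3}$ and $k\geq C$. For large $C$,
Theorem~\ref{thm:lifting} therefore gives
$k^{d/4}\leq\srank(A_{f,k})\leq k^{2d}$. Now
apply~\eqref{eqn:paturi-simon}.
\end{proof}

\begin{remark}
The proof uses the sign of $P_{z,y}$ only where $\psi(y|_z)\neq0$. A
partial Boolean function has a dual witness supported on its domain, so
Theorem~\ref{thm:lifting} holds for partial functions as well, with the
undefined entries of $A_{f,k}$ left unconstrained.
\end{remark}

\section{Main Result and Generalizations}
\label{sec:main}

We now apply the lifting theorem to the halfspaces of
Theorem~\ref{thm:sherstov}. Their conjunction has threshold degree linear
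in the number of variables, so a constant $k$ suffices and the number of
variables grows only by a constant factor. Throughout this section,
$\gamma$, $m_0$, and $h_m$ are as in Theorem~\ref{thm:sherstov}, in either
of its versions.

\begin{theorem}[Main result]
\label{thm:main-detailed}
There is an absolute integer constant $k_0\geq4$ such that for all
$m\geq m_0$ and $k\geq k_0$,
\begin{equation}
\srank(A_{h_m\wedge h_m,\,k})\geq k^{\gamma m/2}.
\label{eqn:main}
\end{equation}
Consequently, $\dc(\Hcal_n)=2^{\Theta(n)}$.
\end{theorem}

\begin{proof}
Choose $k_0\geq4$ so that $\gamma^2k/(120\log k)\geq\sqrt k$ for all
$k\geq k_0$. The function $h_m\wedge h_m$ has $2m$ variables and threshold
degree $d\geq\gamma m$. By Theorem~\ref{thm:lifting},
\[
\srank(A_{h_m\wedge h_m,\,k})
\geq\left(\frac{\gamma^2k}{120\log k}\right)^d
\geq k^{d/2}\geq k^{\gamma m/2}.
\]

Row $z$ of this matrix is the function
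\begin{equation}
y\longmapsto h_m(y_{1,z_1},\dots,y_{m,z_m})\wedge
h_m(y_{m+1,z_{m+1}},\dots,y_{2m,z_{2m}}),
\label{eqn:hard-family}
\end{equation}
which is an intersection of two halfspaces in $2mk$ variables. Given a
large $n$, take $k=k_0$ and $m=\lfloor n/(2k_0)\rfloor$, and add $n-2mk$
dummy variables. The functions~\eqref{eqn:hard-family} then belong to
$\Hcal_n$, whence $\dc(\Hcal_n)\geq k_0^{\gamma m/2}=2^{\Omega(n)}$. The
upper bound holds because the space of all functions on $\zoo^n$ has
dimension $2^n$.
\end{proof}

This proves Theorem~\ref{thm:main}. Families obtained by applying
$h_m\wedge h_m$ to subsets of the variables were put forward as hard
instances for learning in~\cite{She-hardest}.

\subsection*{Typical functions.}
A set of features might fail on a few of the
functions~\eqref{eqn:hard-family} and still represent most of them.
Symmetry excludes this, and hence also excludes randomized choices of
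features.

\begin{theorem}
\label{thm:typical}
There is a constant $c>0$ such that for all large $n$, some probability
distribution on $\Hcal_n$ has the following property. For every linear
space $V$ of functions $\zoo^n\to\RR$ with $\dim V\leq2^{cn}$, a function
drawn from this distribution has a sign-representation in $V$ with
probability at most $2^{-cn}$.
\end{theorem}

\begin{proof}
Let $k=k_0$ and $m=\lfloor n/(2k_0)\rfloor$, and draw the
function~\eqref{eqn:hard-family} with $z\in[k]^{2m}$ uniform. After
setting the dummy variables to $0$, we may regard $V$ as a space of
functions of $y$. Let $Z_V$ be the set of those $z$ whose function has a
sign-representation in $V$. Put $\delta=|Z_V|/k^{2m}$, and assume
$\delta>0$.

Choose $\tau^1,\dots,\tau^t\in(S_k)^{2m}$ independently and uniformly,
where $t=\lfloor(2m\ln k)/\delta\rfloor+1$. A fixed $z$ lies outside
$\bigcup_j\tau^jZ_V$ with probability $(1-\delta)^t<k^{-2m}$. Hence some
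choice of $\tau^1,\dots,\tau^t$ covers all of $[k]^{2m}$.
By~\eqref{eqn:symmetry}, if $v(y)$ sign-represents row $z$, then
$v(\tau^{-1}y)$ sign-represents row $\tau z$. The sum of the $t$
correspondingly permuted copies of $V$ thus sign-represents every row.
Now~\eqref{eqn:main} gives $t\dim V\geq k^{\gamma m/2}$, and so
\[
\delta\leq(2m\ln k+1)\,k^{-\gamma m/2}\dim V=2^{-\Omega(n)}\dim V.
\qedhere
\]
\end{proof}

\subsection*{Communication and circuits.}
For constant $k$, the matrix in~\eqref{eqn:main} has only $2^{O(m)}$ rows
and columns. This is the source of the linear communication bound.

\begin{proof}[Proof of Theorem~\textup{\ref{thm:upp}}]
We may assume that $n$ is large. Let $m=\lfloor n/k_0\rfloor$, and let
$h_m(u)=\sign(w_0+\sum w_iu_i)$ be the efficiently computable halfspace of
Theorem~\ref{thm:sherstov}, with integer coefficients. Index the first
$mk_0$ bits of $x$ and of $y$ by $[m]\times[k_0]$, and define
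\[
F_n(x,y)=\sign\left(w_0+\frac12+
\sum_{i=1}^m\sum_{j=1}^{k_0}w_i\,x_{i,j}\,y_{i,j}\right).
\]
The argument of the sign function is never zero, and as a matrix it has
rank at most $n+1$. Thus $\srank(F_n)\leq n+1$.

Suppose that block $i$ of $x$ has a single $1$, in position $z_i$, for
every $i$. Then $F_n(x,y)=h_m(y|_z)$, because adding $1/2$ does not change
the sign of a nonzero integer. It follows that $F_n\wedge F_n$ contains
$A_{h_m\wedge h_m,\,k_0}$ as a submatrix, and by~\eqref{eqn:main},
\begin{equation}
\srank(F_n\wedge F_n)\geq2^{\Omega(n)}.
\label{eqn:F-and-F}
\end{equation}
The theorem follows from~\eqref{eqn:paturi-simon} and the trivial $O(n)$
upper bound on communication.
\end{proof}

The function $F_n$ is a threshold of at most $n$ conjunctions of two
variables, so it has a threshold-of-majority circuit of linear size. The
next corollary shows that $F_n\wedge F_n$ needs size $2^{\Omega(n)}$. The
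corresponding bound in~\cite{BJ} is $2^{\Omega(\sqrt n)}$.

\begin{corollary}
If $F_n\wedge F_n$ is an arbitrary threshold function of $s$ halfspaces of
weight at most $W$, then $sW\geq2^{\Omega(n)}$.
\end{corollary}

\begin{proof}
We use the argument of Forster et al.~\cite{FKLMSS}. In a halfspace of
weight at most $W$, the contribution of one party's bits takes at most
$W+1$ values, so its matrix has rank at most $W+1$. Hence
$\srank(F_n\wedge F_n)\leq1+s(W+1)$. Compare with~\eqref{eqn:F-and-F}.
\end{proof}

\subsection*{Bounded weights.}
Let $\Hcal_{n,W}\subseteq\Hcal_n$ consist of the intersections of two
halfspaces of weight at most $W$. Klivans, O'Donnell, and
Servedio~\cite{KOS}, building on Beigel et al.~\cite{BRS}, showed that
these functions have threshold degree $O(\log W)$. The resulting bound on
dimension complexity was shown in~\cite{BMT} to be tight for $W$ linear or
polynomial in $n$. By letting $k$ grow, we find that it is tight for
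all~$W$.

\begin{theorem}
\label{thm:weights}
Let $n\geq2$ and $W\geq3$, and put $t=\min\{n,\log W\}$. Then
\[
\dc(\Hcal_{n,W})=\left(\frac{2n}{t}\right)^{\Theta(t)}.
\]
\end{theorem}

\begin{proof}
By the result of~\cite{KOS} just quoted, the multilinear monomials of
degree $O(t)$ suffice as features. Their number is $(2n/t)^{O(t)}$.

For the lower bound, let $m=\lfloor t/(2k_0)\rfloor$. Suppose first that
$m\geq m_0$, and put $k=\lfloor n/(2m)\rfloor$. Then
$k\geq\lfloor k_0n/t\rfloor\geq\max\{k_0,2n/t\}$. Take $h_m$ of weight at
most $2^m\leq W$. The functions~\eqref{eqn:hard-family} use $2mk\leq n$
variables and so belong to $\Hcal_{n,W}$. By~\eqref{eqn:main},
$\dc(\Hcal_{n,W})\geq k^{\gamma m/2}\geq(2n/t)^{\Omega(t)}$.

If $m<m_0$, then $t=O(1)$, and it is enough to show that
$\dc(\Hcal_{n,W})\geq n$. The class contains the $n$ functions
$\sign(1-2x_i)$. Any sign-representations $v_1,\dots,v_n$ of these
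functions are linearly independent. Indeed, given $\lambda\neq0$, choose
$x$ with $\lambda_i(1-2x_i)\geq0$ for all $i$; then
$\sum\lambda_iv_i(x)>0$.
\end{proof}

\subsection*{A halfspace and a majority.}
Our last application uses the lifting theorem with $d$ much smaller than
$m$. Let $\Mcal_n\subseteq\Hcal_n$ consist of the intersections of a
halfspace with the majority of a subset of the variables.

\begin{theorem}
\label{thm:mixed}
$\dc(\Mcal_n)\geq\exp\{\Omega(n^{1/4}\sqrt{\log n})\}$.
\end{theorem}

\begin{proof}
By~\cite[\S6]{She-opt}, there are a constant $c>0$ and halfspaces $g_m$ on
$\zoo^m$ such that $d=\degthr(g_m\wedge\MAJ_m)\geq c\sqrt{m\log m}$ for
all large $m$. Let $C=\lceil480/c^2\rceil$,
$m=\lfloor\sqrt{n/(2C)}\rfloor$, and $k=Cm$. For large $n$ we have
$\log k\leq2\log m$, so that
\[
\frac{d^2}{30\,(2m)^2}\cdot\frac k{\log k}\geq\frac{c^2C}{240}\geq2.
\]
Theorem~\ref{thm:lifting} gives $\srank(A_{g_m\wedge\MAJ_m,\,k})\geq2^d$.
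The rows of this matrix use $2mk\leq n$ variables and belong to $\Mcal_n$,
and $d=\Omega(n^{1/4}\sqrt{\log n})$.
\end{proof}

\begin{remark}
We do not claim that Theorem~\ref{thm:mixed} is tight. The degree bound
in~\cite[\S6]{She-opt} gives
$\dc(\Mcal_n)\leq\exp\{O(\sqrt n\log^2n)\}$. A version of
Theorem~\ref{thm:lifting} with constant $k$ for every $f$ would close this
gap up to logarithmic factors in the exponent. We also leave open the
question of Hatami et al.~\cite{HHPTZ} whether $\srank(F\wedge F)$ is
bounded by some function of $\srank(F)$.
\end{remark}

\end{document}
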